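\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theor}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[lemma]{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\z}{\mathbb{Z}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\co}{\mathcal{O}}
\newcommand{\cl}{\mathcal{L}}
\newcommand{\ce}{\mathcal{E}}
\newcommand{\cf}{\mathcal{F}}
\newcommand{\cg}{\mathcal{G}}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title[Homogeneous linear systems on $K3$ surfaces]{Homogeneous linear systems through fat points on very general $K3$ surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Linear systems, fat points, $K3$ surfaces, total positivity.}
\subjclass{14C20, 14J28.}

\begin{abstract}
We study the systems of curves in $|dH|$ with $n$ general points of multiplicity $m$ on a very general polarized $K3$ surface of genus $g$. We prove that they are non-special, for all $d$ and $m$, when $g\geq 45$ is odd and $n\geq 2$, when $g\geq 3$ and $n\geq 55$, and when $g=2$ and $n\geq 140$. A theorem of De Volder and Laface gave non-speciality for $n=4^u9^w$, assuming it for one point. We need no such assumption.
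\end{abstract}
\maketitle

\section{Introduction}

We work over $\C$.

Let $S$ be a $K3$ surface whose Picard group is generated by an ample class $H$, and put $\gamma=H^2=2g-2$. Write $\cl=\cl^\gamma(d,m^n)$ for the system of curves in $|dH|$ having multiplicity at least $m$ at $n$ general points. Its dimension is at least $\max\{v,-1\}$, where
\[
v=\frac{\gamma d^2}{2}+1-n\,\frac{m(m+1)}{2},
\]
and $\cl$ is called \emph{special} when this inequality is strict.

De Volder and Laface conjectured that, even with unequal multiplicities, the only special systems are $\cl^4(d,2d)$ and $\cl^2(d,d^2)$ with $d\geq2$ \cite[Conjecture~2.3~(i)]{DL1}. They proved that $\cl^\gamma(d,m^n)$ is non-special for $n=4^u9^w$ provided that all the one-point systems $\cl^\gamma(d,\mu)$ are, and they settled most of these cases on quartics \cite[Theorems~4.1 and~5.1]{DL2}.

Other results restrict $m$ or $d$. They cover $d$ large in terms of $S$ and $m$ \cite{AH}, multiplicities at most $4$ on quartics \cite{Hu}, and $d=1$ on a very general surface \cite{Za1,Za2}. The $n$-point Seshadri constant of $H$ is now known to be maximal for $n$ large in terms of $(S,H)$ \cite{OA2}, and for $n=1$ on the very general surface of degree two \cite{Ro}. Maximality gives non-speciality when $\gamma d^2<nm^2$ or $\gamma d^2>n(m+1)^2$, but this omits the range in which $v$ changes sign.

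We take $(S,H)$ \emph{very general}, that is, outside a countable union of proper closed subsets of the moduli space. We prove that \emph{$\cl^\gamma(d,m^n)$ is non-special for all $d$ and $m$ in each of the following cases:}
\begin{enumerate}
\item $4\mid\gamma$, $n\geq2$, and either $\gamma\geq 88$ or $\gamma n>216$;
\item $\gamma\geq4$ and $n\geq55$;
\item $\gamma=2$ and $n\geq140$.
\end{enumerate}
This is not the whole conjecture. Among homogeneous systems it leaves open the case $n=1$ (see Remark~\ref{onepoint}), finitely many other pairs $(\gamma,n)$ in odd genus, and the smaller values of $n$ in even genus.

In Section~\ref{degen} we specialize $S$ to a Kummer surface and degenerate its theta functions to monomials in a parallelogram of arbitrary slope. Letting theta functions tend to monomials with a free slope, and then counting these along parallel lines, is the idea of OpenAI's proof of Nagata's conjecture \cite{OA1}, as explained in \cite{Te}; see \cite{Du} for earlier use of such diagrams. We then apply a de Jonqui\`eres transformation centered at a symmetric set of points. Transformations of this kind are used for Seshadri constants in \cite{LU}.

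These steps determine the dimension only up to an error coming from the boundary of the polygon, and the main work is to remove it. Section~\ref{odd} does so in odd genus, by moving the error into one row of monomials and proving a total positivity statement for that row. Section~\ref{even} treats even genus, using collisions of four points.

\section{Preliminaries}

We write $t_+=\max\{t,0\}$ and $h^0(\cl)=\dim\cl+1$. Thus $\cl$ is non-special if and only if $h^0(\cl)\leq(v+1)_+$. This always holds for $m=1$.

Let $V$ be a finite-dimensional space of holomorphic functions on a connected smooth surface. We write $V(-mp)$ for the subspace of functions with multiplicity at least $m$ at $p$, and $h(V;m^n)$ for the least dimension of $V(-mp_1-\dots-mp_n)$ over distinct points. It is attained at general points, and it is unchanged by \'etale pull-back.

We use semicontinuity throughout. In particular, if bases of spaces $V_t$ converge locally uniformly to a basis of $V$, then $h(V_t;m^n)\leq h(V;m^n)$ near the limit.

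By the Vandermonde determinant, the span of $c$ distinct powers of $Y$ has vanishing orders $0,\dots,c-1$ at $Y=1$. Hence, under $Y=e^{\epsilon\eta}$ or $Y=1+\epsilon\eta$,
\begin{equation}\label{vdm}
\langle Y^{y_1},\dots,Y^{y_c}\rangle\longrightarrow\C[\eta]_{<c}\qquad(\epsilon\to0).
\end{equation}
For a finite set $P\subset\z^2$, let $\langle P\rangle$ be the span of the $X^xY^y$ with $(x,y)\in P$. Let $U_j$ be the set of $x$ such that $P$ has more than $j$ points with first coordinate $x$. Applying \eqref{vdm} to each column, we see that $\langle P\rangle$ tends to
\[
V(P)=\langle X^x\eta^j : j\geq0,\ x\in U_j\rangle .
\]
The substitution $Y=e^{\epsilon\eta}$ turns the involution $(X,Y)\mapsto(1/X,1/Y)$ into $(X,\eta)\mapsto(1/X,-\eta)$. We denote both by a bar, and invariants by a superscript $+$. If $P=-P$, then $\langle P\rangle^+$ tends to $V(P)^+$.

The next lemma is a form of the four-point degeneration of \cite{Ev,DL2}. Its transversality argument goes back to \cite{CM}.

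\begin{lemma}\label{four}
For every point $p$ and every $n\geq0$,
\[
h(V;m^{n+4})\leq\max\bigl\{h(V(-(2m+1)p);m^n),\ h(V(-2mp);m^n)-m\bigr\}.
\]
\end{lemma}

\begin{proof}
After imposing $n$ general points we may assume $n=0$. Take coordinates $u_1,u_2$ at $p$, and regard $K=V(-2mp)/V(-(2m+1)p)$ as a space of binary forms of degree $2m$. At a general point of $\p^1$ its vanishing orders are $0,\dots,\dim K-1$. So, for a general linear form $u$, it meets the multiples of $u^m$ in dimension $(\dim K-m)_+$.

By \eqref{vdm}, this space of multiples lies in the closure of the $GL_2$-orbit of $F=\langle u_1^{2i}u_2^{2m-2i}:0\leq i\leq m\rangle$. After a linear change of coordinates we therefore have $\dim(K\cap F)\leq(\dim K-m)_+$.

The ideal $(u_1^2-\epsilon,u_2^2-\epsilon)^m$ defines four points of multiplicity $m$, and its flat limit is $(u_1^2,u_2^2)^m$. The elements of $V$ in this last ideal form a space of dimension at most $\dim V(-(2m+1)p)+\dim(K\cap F)$.
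\end{proof}

\section{Degeneration to spaces of monomials}\label{degen}

\subsection{The degeneration of the surface}
Put $\kappa=\lceil\gamma/4\rceil$ and $b=\kappa d$. For an irrational $s>0$, let $I$ consist of the $d+1$ integers from $d\lfloor sb/d\rfloor$ to $d\lfloor sb/d\rfloor+d$. Define
\[
P=\{(x,y)\in\z^2:|y|<b,\ |x-sy|\leq d\}\ \cup\ \pm(I\times\{b\}).
\]
This symmetric set lies in the parallelogram $|y|\leq b$, $|x-sy|\leq d$, and $\dim\langle P\rangle^+=2db+2$. Let $o=(1,1)\in(\C^*)^2$.

\begin{prop}\label{kummer}
Let $V=\langle P\rangle^+$ if $\gamma=4\kappa$, and $V=\langle P\rangle^+(-2d\,o)$ if $\gamma=4\kappa-2$. Then $h^0(\cl)\leq h(V;m^n)$.
\end{prop}

\begin{proof}
Let $\Theta$ be a symmetric polarization of type $(1,\kappa)$ on an abelian surface $B$. Let $S_0$ be the smooth Kummer surface and $C\subset S_0$ the curve over the origin. The bundle $\Theta^2$ descends to a class $H_0$ with $H_0^2=4\kappa$. This class is primitive, being the image of $c_1(\Theta)$ under the primitive embedding $H^2(B,\z)(2)\subset H^2(S_0,\z)$ \cite[Chapter~VIII]{BHPV}. The class $H_0-C$ is also primitive, since it has degree $2$ on $C$ and square $4\kappa-2$.

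Let $H'$ be the one of these two classes with square $\gamma$. The sections of $dH'$ are the even sections of $\Theta^{2d}$, with multiplicity at least $2d$ at the origin in the second case. A very general deformation of $(S_0,H')$ has Picard group generated by the ample class $H'$. The moduli space in degree $\gamma$ is irreducible, so $h^0(\cl)$ is at most the corresponding dimension on $S_0$.

Now let $q(x,y)=(x-sy)^2+2d^2y^2$ and $t>0$. Consider the series
\[
\theta_O=\sum_{(x,y)\in O}e^{-tq(x,y)}X^xY^y,
\]
where $O$ runs over the orbits in $\z^2$ of the group generated by $-1$ and the translations in $2d\z\times2b\z$. They are the standard basis of even sections of $\Theta^{2d}$ for such a pair $(B,\Theta)$, with $B$ a quotient of $(\C^*)^2$.

On an orbit, $q$ is minimized by making first $|y|$ and then $|x-sy|$ as small as possible. As $s$ is irrational, the minimum is attained exactly on $O\cap P$, which has the form $\{\pm(x,y)\}$. After rescaling, the $\theta_O$ therefore converge to a basis of $\langle P\rangle^+$ as $t\to\infty$. Semicontinuity finishes the proof.
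\end{proof}

\subsection{An elementary transformation}
For integers $r=(r_0,\dots,r_N)$, consider on the $X$-line $\p^1$ the bundle
\[
\ce(r)=\bigoplus_{j=0}^N\co(r_j[0]+r_j[\infty])\,\eta^j .
\]
Its sections are spanned by the $X^x\eta^j$ with $|x|\leq r_j$. The degree of a rational function of $X$ means its order of pole at $\infty$.

Fix integers $1\leq\omega\leq n$. Let $\beta=(1+X/2)^{n-\omega}$, let $\alpha$ be a general polynomial of degree $n$, and put
\[
\ell=\alpha+\beta\eta,\qquad\bar\ell=\bar\alpha-\bar\beta\eta,\qquad
\Delta=\bar\beta\ell+\beta\bar\ell=\alpha\bar\beta+\bar\alpha\beta .
\]
Since $\beta$ and $\bar\beta$ are coprime, $\Delta=0$ would make $\alpha/\beta$ an anti-invariant polynomial, hence zero. So $\alpha\mapsto\Delta$ is injective, and $\Delta$ is a general polynomial of degree $n$ in $X+1/X$. It follows that $\ell=\bar\ell=0$ defines a set $Z\subset\C^*\times\C$ of $2n$ points. They lie over distinct values of $X$ and form $n$ orbits of the involution. Let $\cf(r)\subset\ce(r)$ be the subsheaf of functions with multiplicity at least $N$ along $Z$.

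\begin{lemma}\label{split}
Suppose that $0\leq r_j-r_{j+1}\leq\omega$ for all $j$. Then
\[
\cf(r)\cong\bigoplus_{j=0}^N\co(r_j+r_{N-j}-nN).
\]
Its sections are the sums $\sum_j g_j\bar\ell^{\,j}\ell^{N-j}$, where $g_j$ is a Laurent polynomial in $X$ with exponents in $[nj-r_{N-j},\ r_j-n(N-j)]$.
\end{lemma}

\begin{proof}
We first check that the $\bar\ell^{\,j}\ell^{N-j}$ are a basis of $\cf(r)$ over $\C^*$. This is clear where $\Delta\neq0$. Near a root of $\Delta$ we may replace $\ell,\bar\ell$ by $\ell,\Delta$, which are local coordinates at the point of $Z$. A function $\sum_{i\leq N}a_i(X)\ell^i$ has multiplicity at least $N$ there exactly when $\Delta^{N-i}$ divides $a_i$ for all $i$, as required.

At $\infty$, consider the linear substitution sending $1$ to $X^{-n}\ell$ and $\eta$ to $\bar\ell$. Its matrix is invertible over the local ring, and its off-diagonal entry $X^{-n}\beta$ has degree at most $-\omega$. Such matrices form a group. The $N$-th symmetric power of any of them sends $\eta^j$ to a combination of the $\eta^i$ with coefficients of degree at most $-\omega(i-j)_+$. By the hypothesis on $r$, this group preserves the stalk of $\ce(r)$. So the condition at $\infty$ is $\deg g_j\leq r_j-n(N-j)$. The involution replaces $g_j$ by $\bar g_{N-j}$, and this gives the condition at $0$.
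\end{proof}

\section{Homogeneous linear systems in odd genus}\label{odd}

Throughout this section $4\mid\gamma$, so that $\gamma d^2=4db$. We prove the following.

\begin{theor}\label{thodd}
Let $S$ be a very general $K3$ surface of degree $\gamma$ divisible by $4$, and let $n\geq2$. If $\gamma\geq88$ or $\gamma n>216$, then $\cl^\gamma(d,m^n)$ is non-special for all $d$ and $m$.
\end{theor}

We use Lemma~\ref{split} with $N=m$. It is enough to find $s$ and $Z$ such that the restriction of $V(P)$ to the $2n$ points of multiplicity $m$ along $Z$ has maximal rank. Indeed, this map is equivariant, so its invariant part then has maximal rank too, and Proposition~\ref{kummer} applies.

Put
\[
r_j=\lfloor s(b-j)+d\rfloor,\qquad w=s(2b-m)+2d .
\]
Then
\begin{equation}\label{sums}
r_{j+1}+r_{m-j+1}>w-2s-2,\qquad r_j+r_{m-1-j}\leq w+s,
\end{equation}
and
\begin{equation}\label{ends}
w-2s=\frac{\gamma d^2-2d}{m+1}\ \text{ at } s=\frac{2d}{m+1},\qquad
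w+s=\frac{\gamma d^2+2d}{m}\ \text{ at } s=\frac{2d}{m}.
\end{equation}

\begin{lemma}\label{columns}
We have $U_j\subset[-r_j,r_j]$, and $U_j$ is empty for $j>2d/s$. If $j+1<\min\{2d/s,2b\}$, then $U_j$ contains all integers in $[-r_{j+1},r_{j+1}]$.
\end{lemma}

\begin{proof}
By symmetry take $x\geq0$, and let $J=[(x-d)/s,(x+d)/s]$. The column of $P$ over $x$ lies in $J\cap[-b,b]$, which gives the first two claims. It contains all integers of $J\cap(-b,b)$. In the situation of the last claim this interval has length at least $j+1$. It is open only if it equals $(-b,b)$, and then it is longer than $j+1$. In either case it contains at least $j+1$ integers.
\end{proof}

\begin{prop}\label{far}
Let $n\geq1$ and $\gamma n\geq8$. If $|\gamma d^2-nm(m+1)|>2d$, then $\cl$ is non-special.
\end{prop}

\begin{proof}
We take $\omega=n$, so $\beta=1$.

Suppose that $\gamma d^2>nm(m+1)+2d$. We show that the conditions are independent, so we may add points. If $n(m+1)<2d$, replace $n$ by the least $n^*$ with $n^*(m+1)\geq2d$. The hypothesis persists, because
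\[
n^*m(m+1)+2d\leq(2d+m)m+2d<\gamma d^2 .
\]
Here we use $m<d-1$ if $n\geq2$, and $m\leq2d-2$ if $\gamma\geq8$. So assume $n(m+1)\geq2d$.

By \eqref{ends}, an irrational $s$ slightly below $2d/(m+1)$ satisfies $s<n$ and $w-2s>nm$. Also $2b>m+1$, since $2b(2b-1)\geq\gamma d^2-2d>m(m+1)$. By Lemma~\ref{columns}, $V(P)$ contains the sections of $\ce(r_1,\dots,r_{m+1})$. By Lemma~\ref{split} and \eqref{sums}, every summand of $\cf(r_1,\dots,r_{m+1})$ has degree at least $-1$. Its $H^1$ vanishes, so the restriction map is surjective.

Suppose that $\gamma d^2<nm(m+1)-2d$. Then $2d(2d+1)<nm(nm+1)$, so $2d<nm$. An irrational $s$ slightly above $2d/m$ satisfies $s<n$ and $w+s<n(m+1)$. By Lemma~\ref{columns}, an element of the kernel is a section of $\cf(r_0,\dots,r_m)$ whose coefficient $\sum(-1)^jg_j$ of $\eta^m$ vanishes. The intervals of exponents of the $g_j$ move to the right as $j$ grows, and by \eqref{sums} they are disjoint. So all the $g_j$ vanish.
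\end{proof}

The remaining range needs a positivity statement.

\begin{lemma}\label{positive}
For $1\leq l\leq K$ let $p_l=X+c_l$ and $q_l=1+c'_lX$, where $c_l,c'_l\in\{0,\frac12\}$. The polynomials
\[
B_k=p_1\cdots p_k\,q_{k+1}\cdots q_K\qquad(0\leq k\leq K)
\]
form a basis of $\C[X]_{\leq K}$. Suppose that $k_0<\dots<k_u$ satisfy
\[
\ord_0B_{k_i}\leq i,\qquad K-\deg B_{k_i}\leq u-i\qquad(0\leq i\leq u).
\]
Then every maximal minor of the coefficient matrix of $B_{k_0},\dots,B_{k_u}$ is positive.
\end{lemma}

\begin{proof}
Set $c_l=c'_l=0$ and $p_l=X$ for $l\leq0$, and let $B_k^t=p_{1-t}\cdots p_{k-t}\,q_{k+1}\cdots q_K$. From $p_{k-t}=(1-c_{k-t}c'_k)X+c_{k-t}q_k$ we get
\[
B_k^t=(1-c_{k-t}c'_k)\,B_k^{t+1}+c_{k-t}\,B_{k-1}^t .
\]
Consider the planar network with vertices $(k,t)$, $0\leq k,t\leq K$. For $t<K$ it has an edge from $(k,t)$ to $(k,t+1)$ of weight $1-c_{k-t}c'_k>0$, and an edge from $(k,t)$ to $(k-1,t)$ of weight $c_{k-t}\geq0$. Its path matrix $L$ expresses the $B_k$ in terms of the $B_k^K=X^kq_{k+1}\cdots q_K$. It is triangular with positive diagonal. By the Lindstr\"om--Gessel--Viennot lemma \cite{GV}, each minor of $L$ is the total weight of the families of disjoint paths joining its sources to its sinks. So all minors are non-negative.

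We claim that the minor with rows $k_0<\dots<k_u$ and columns $y_0<\dots<y_u$ is positive, provided that $y_i\leq k_i$ for all $i$ and that $\ord_0B_{k_i}\leq i$ whenever $y_i<k_i$. Let $l_1<l_2<\cdots$ be the indices with $c_l\neq0$. For $y_i<k\leq k_i$ we have $k>i$, and at most $i$ of $c_1,\dots,c_k$ vanish. Hence $l_{k-i}\leq k$.

Let the $i$-th path step from $k$ to $k-1$ at time $t=k-l_{k-i}$. These edges have positive weight, and the times do not decrease along the path. If a path with index $i'<i$ visits position $k-1$, it leaves it at time $k-1-l_{k-1-i'}<k-l_{k-i}$, before the $i$-th path arrives. It never visits $k_i$. So the paths are disjoint, and the claim follows.

Now apply the same construction to the reversed polynomials $X^KB^K_{K-k}(1/X)$. It shows that the coefficient matrix $L'$ of the $B_k^K$ is invertible and has non-negative minors. Its minor with rows $(y_i)$ and columns $(x_i)$ is positive, provided that $x_i\geq y_i$ for all $i$ and that $K-\deg B_{y_i}\leq u-i$ whenever $x_i>y_i$.

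The coefficient matrix of the $B_k$ is $LL'$. In the Cauchy--Binet expansion of its minor with rows $(k_i)$ and columns $(x_i)$, all terms are non-negative. The term with $y_i=\min\{k_i,x_i\}$ is positive.
\end{proof}

\begin{prop}\label{near}
If $n\geq2$ and $nm>12d$, then $\cl$ is non-special.
\end{prop}

\begin{proof}
By Proposition~\ref{far} we may assume $|\gamma d^2-nm(m+1)|\leq2d$. In particular $b>3m$.

\emph{Step 1: the slope.} Put $\omega=\lceil n/3\rceil$, so that $\omega\leq n/2$. For $s\leq2d/m$ we have $s<n/6$, hence $2s<\omega$ and $3s+\omega<n$. By \eqref{ends}, the increasing function $w+s$ is less than $n(m+1)$ at $s=2d/(m+1)$, and at least $n(m+1)$ at $s=2d/m$. Choose an irrational $s$ slightly below the value where it equals $n(m+1)$. Then
\begin{equation}\label{choice}
m<2d/s<m+1,\qquad w+s<n(m+1),\qquad w-2s>nm+\omega .
\end{equation}
Moreover $0\leq r_j-r_{j+2}\leq\omega$ for all $j$.

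\emph{Step 2: the equations.} By Lemmas~\ref{split} and~\ref{columns}, the kernel of the restriction map consists of the sections $f=\sum g_j\bar\ell^{\,j}\ell^{m-j}$ of $\cf(r_0,\dots,r_m)$ such that:
\begin{enumerate}
\item[(a)] for $j<m$, the coefficient of $X^{\pm x}\eta^j$ vanishes for each integer $x$ in $(r_{j+1},r_j]\setminus U_j$;
\item[(b)] the coefficient $f_m=\sum g_j(-\bar\beta)^j\beta^{m-j}$ of $\eta^m$ has its exponents in $U_m$.
\end{enumerate}
Let $\mu_j$ be the number of integers $x$ in (a). Put $r'_j=r_j-\mu_j$ for $j<m$, and $r'_m=r_m$. Then $r_{j+1}\leq r'_j\leq r_j$, and $|U_j|=2r'_j+1$ for $j<m$.

The degree bounds in the proof of Lemma~\ref{split} show that the coefficient of $\eta^j$ in $f$ equals $(-\bar\beta)^j\alpha^{m-j}g_j$ up to terms of degree at most $r_{j+1}$. Indeed, terms with $g_i$, $i>j$, have degree at most $r_{j+1}$. All the other error terms involve $\beta$, so they have degree at most $r_{j-1}-\omega\leq r_{j+1}$. Thus (a) says that $X^x$ does not occur in $\bar\beta^j\alpha^{m-j}g_j$ or in $\bar\beta^j\alpha^{m-j}\bar g_{m-j}$.

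In this form, (a) and (b) are linear equations on the $g_j$ which make sense for every $\alpha$. We bound their solution space for general $\alpha$ by specializing to
\[
\alpha=\sum_{i=0}^n\frac{\lambda^i}{i!}X^{n-i},\qquad\lambda\to\infty .
\]
Fix $j<m$, and list the coefficients of $g_j$ from the top as $G_0,G_1,\dots$. The first equation for $x=r_j-i$ reads $\sum_{i'\leq i}a_{i-i'}G_{i'}=0$. Here $i<\omega$, and $a_i$ is a polynomial in $\lambda$ with leading term $((m-j)\lambda)^i/i!$.

Among the maximal minors of these $\mu_j$ equations, the one on the columns $0,\dots,\mu_j-1$ has strictly the largest degree in $\lambda$. Its leading coefficient is a non-zero multiple of a Vandermonde determinant. So these equations tend to $G_0=\dots=G_{\mu_j-1}=0$, and likewise for $\bar g_{m-j}$. Condition (b) does not involve $\alpha$. We may therefore replace (a) by:
\begin{enumerate}
\item[(a$'$)] the exponents of $g_j$ lie in $[nj-r'_{m-j},\ r'_j-n(m-j)]$.
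\end{enumerate}

\emph{Step 3: the last row.} The interval in (a$'$) contains $e_j=r'_j+r'_{m-j}-nm+1$ integers. Put
\[
K=2r_m,\qquad z_j=nj+r_m-r'_{m-j},\qquad o_j=z_j-(n-\omega)j .
\]
Then $o_0=z_0=0$ and $z_j+e_j-1=K-z_{m-j}$. From $0\leq r'_j-r'_{j+1}\leq\omega$, \eqref{sums} and \eqref{choice} we obtain
\begin{equation}\label{blocks}
0\leq o_{j+1}-o_j\leq\omega,\qquad e_j\geq\omega,\qquad z_j+e_j\leq z_{j+1}.
\end{equation}
As $g_j$ varies, its contribution to $X^{r_m}f_m$ runs through
\begin{equation}\label{block}
X^{o_j}\,(X+\tfrac12)^{(n-\omega)j}\,(1+\tfrac12X)^{(n-\omega)(m-j)}\;\C[X]_{<e_j}.
\end{equation}

Since the $o_j$ do not decrease, we can choose $p_1,\dots,p_K\in\{X,X+\frac12\}$ with
\[
p_1\cdots p_{z_j}=X^{o_j}(X+\tfrac12)^{(n-\omega)j}\qquad(0\leq j\leq m).
\]
Put $q_l=Xp_{K+1-l}(1/X)$ and form the basis $B_k$ of Lemma~\ref{positive}. The $B_k$ with $z_j\leq k<z_j+e_j$ lie in \eqref{block}, so they are a basis of it. These ranges of $k$ are disjoint by \eqref{blocks}. List their union as $k_0<\dots<k_u$.

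If $k_i=z_j+t$ with $0\leq t<e_j$, then \eqref{blocks} gives
\[
\ord_0B_{k_i}\leq o_j+t\leq e_0+\dots+e_{j-1}+t=i .
\]
The other hypothesis of Lemma~\ref{positive} follows by the symmetry $k\mapsto K-k$. So any set of coefficients of $f_m$ imposes conditions of maximal rank on the $g_j$ satisfying (a$'$). The solution space of (a$'$) and (b) thus has dimension
\[
\Bigl(\sum_je_j-(K+1-|U_m|)\Bigr)_+=\bigl(|P|-nm(m+1)\bigr)_+ .
\]
Hence the restriction map has maximal rank.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thodd}]
Suppose that $\cl$ is special, so $m\geq2$. Propositions~\ref{near} and~\ref{far} give $nm\leq12d$ and $\gamma d^2\leq nm(m+1)+2d$. Hence $\gamma d\leq12m+14$, and in fact $\gamma d\leq12(m+1)$ because $4\mid\gamma$. It follows that $\gamma n\leq144(m+1)/m\leq216$ and $\gamma\leq144/n+12\leq84$.
\end{proof}

\begin{rem}\label{onepoint}
Let $4\mid\gamma$ and $\gamma\geq8$. For each $d$, at most one $\mu$ satisfies $|\gamma d^2-\mu(\mu+1)|\leq2d$. By Proposition~\ref{far}, the one-point hypothesis of \cite[Theorem~4.1]{DL2} holds for every other $\mu$.
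\end{rem}

\section{Homogeneous linear systems in even genus}\label{even}

Theorem~\ref{thodd} covers $n\geq55$ whenever $4\mid\gamma$. The next theorem completes the result announced in the introduction.

\begin{theor}\label{theven}
Let $S$ be a very general $K3$ surface of degree $\gamma\equiv2\pmod4$. Assume that $n\geq55$ if $\gamma\geq6$, and that $n\geq140$ if $\gamma=2$. Then $\cl^\gamma(d,m^n)$ is non-special for all $d$ and $m$.
\end{theor}

In this section $N=2m$, $M=2m+1$, and sequences are indexed by $0\leq j\leq N$. We first show that groups of four points absorb a bounded deviation of $r$ from an affine function.

\begin{lemma}\label{absorb}
Let $\nu\geq1$, and let $R$ be an affine function with slope in $[-\nu,0]$. Suppose that the integers $r_j$ satisfy $|r_j-R(j)|\leq\delta$, and put $\varepsilon=|\frac12+\sum_j(r_j-R(j))|$. If $M\delta+\varepsilon\leq\nu m$, then
\[
h\bigl(H^0(\ce(r))^+;m^{4\nu}\bigr)\leq\Bigl(\sum_jr_j+m+1-2\nu m(m+1)\Bigr)_+ .
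\]
\end{lemma}

\begin{proof}
Construct $Z$ and $\cf(r)$ with both $n$ and $\omega$ replaced by $\nu$. Let $\pi:\p^1\to\p^1$ be the map $\xi=X+1/X$, and write
\[
\cg(r)=(\pi_*\cf(r))^+=\bigoplus_j\co(a_j-1).
\]
Its Euler characteristic is $\sum a_j=\sum r_j+m+1-\nu mM$. So the bound to be proved is $(\sum a_j-\nu m)_+$.

Lemma~\ref{split} applies to $r^-_j=\lceil R(j)-\delta\rceil$ and $r^+_j=\lfloor R(j)+\delta\rfloor$, and $\cg(r^-)\subset\cg(r)\subset\cg(r^+)$. Recall that $\pi_*\co(e-1)=\co(\lceil e/2\rceil-1)\oplus\co(\lfloor e/2\rfloor-1)$. Comparing least and greatest summands, we find
\[
|a_j-(R(m)-\nu m+\tfrac12)|\leq\delta+\tfrac12 .
\]
If $a$ is the mean of the $a_j$, then $|a_j-a|\leq D$ with $D=\delta+\frac12+\varepsilon/M$. By hypothesis $M(D-\frac12)\leq\nu m$.

Raising the multiplicity from $2m$ to $2m+1$ along one orbit of $Z$ twists $\cg(r)$ by $\co(-1)$. Apply Lemma~\ref{four} at one point of each orbit. The left side of our inequality is then at most
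\[
\max_{0\leq i\leq\nu}\Bigl(\sum_j(a_j-i)_+-(\nu-i)m\Bigr).
\]
This expression is convex in $i$, so only $i=0$ and $i=\nu$ matter.

Let $i=0$. There is nothing to prove if all $a_j\geq0$. Otherwise $a\leq D-1$. Bounding $t_+$ by its chord on $[a-D,a+D]$ then gives
\[
\sum(a_j)_+\leq\tfrac12M(a+D)_+\leq M(D-\tfrac12)\leq\nu m,
\]
so the expression is at most $0$.

Let $i=\nu$. The expression is $0$ if all $a_j\leq\nu$. Otherwise the same estimate gives $\sum(\nu-a_j)_+\leq\nu m$, whence $\sum(a_j-\nu)_+\leq\sum a_j-\nu(m+1)$.
\end{proof}

For a sequence of integers $\lambda$, put $W(\lambda)=\bigoplus_j\zeta^j\,\C[\xi]_{<\lambda_j}$. For $n_0=0,2,3,5$ respectively, put
\[
\mu_j=0,\qquad\lceil j/2\rceil,\qquad\lceil(2m+j)/4\rceil,\qquad\lceil j/2\rceil+\lceil(2m+j)/4\rceil .
\]
Then $\sum\mu_j=n_0m(m+1)/2$. There is an affine function $\mu^*$, with slope in $[0,\frac34]$, such that
\begin{equation}\label{mu}
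|\mu_j-\mu^*(j)|\leq n_0/8,\qquad\sum_j(\mu^*(j)-\mu_j)=n_0/8 .
\end{equation}
It is obtained by dropping the ceilings and adding $n_0/8$.

\begin{lemma}\label{fold}
Let $r_j=\lambda_j-\mu_j-j-1$. Then
\[
h(W(\lambda);m^{4\nu+4+n_0})\leq h\bigl(H^0(\ce(r))^+;m^{4\nu}\bigr).
\]
\end{lemma}

\begin{proof}
Any $k$ points of multiplicity $m$, over distinct values of $\xi$, define a $\C[\xi]$-submodule of $\C[\xi][\zeta]_{\leq N}$ of colength $km(m+1)/2$. Call a sequence $\phi$ a \emph{$k$-shape} if $\bigoplus\xi^{\phi_j}\C[\xi]\zeta^j$ is in the closure of this family in the Quot scheme. The closure is invariant under translations of $\xi$, and under $GL_2$ acting on $\C[\zeta]_{\leq N}$ as on binary forms.

The sum of a $k$-shape and a $k'$-shape is a $(k+k')$-shape: place them over $\xi=0$ and $\xi=\epsilon$, and let $\epsilon\to0$. The reverse of a $k$-shape is a $k$-shape, by $\zeta\mapsto1/\zeta$. So is its increasing rearrangement, by \eqref{vdm} applied to the coefficient of each power of $\xi$.

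The sequence $(m-j)_+$ is a $1$-shape. Adding its reverse gives $|j-m|$, which rearranges to the $2$-shape $\lceil j/2\rceil$. Adding $(m-j)_+$ to this gives $\lceil(m+|j-m|)/2\rceil$, which rearranges to the $3$-shape $\lceil(2m+j)/4\rceil$. So $\mu$ is an $n_0$-shape.

Specialize $4+n_0$ of the points to the shape $\lceil j/2\rceil$ over each of $\xi=\pm2$ and the shape $\mu$ over $\xi=c$. Then let $c\to\infty$. The other $4\nu$ points are now imposed on
\[
\bigoplus_j\zeta^j(\xi^2-4)^{\lceil j/2\rceil}\,\C[\xi]_{<\lambda_j-\mu_j-2\lceil j/2\rceil}.
\]
The substitution $\xi=X+1/X$, $\zeta=\eta/(X-1/X)$ turns this space into $H^0(\ce(r))^+$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theven}]
\emph{Step 1: reductions.} If $v\geq-1$ still holds for $n+1$ points, it suffices to treat $n+1$ points. If $v\leq-1$ already holds for multiplicity $m-1$, it suffices to treat $m-1$. So we may assume that $m\geq2$ and
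\begin{equation}\label{critical}
nm(m-1)<\gamma d^2+4<(n+1)m(m+1).
\end{equation}
In particular $(2d/M)^2<(n+1)/\gamma$. Put
\[
(\rho,n_1)=\begin{cases}(d,n)&\text{if }\gamma\geq6,\\(d-m,n-2)&\text{if }\gamma=2,\end{cases}
\qquad s=\frac{2\rho}{M}.
\]
We have $b\geq M$. For $\gamma\geq6$ this follows from $4b^2\geq\gamma d^2+4>50m(m-1)\geq4M^2$. For $\gamma=2$, \eqref{critical} gives $b=d>5m$, and hence also $s>2$.

\emph{Step 2: a trapezoid.} Apply Proposition~\ref{kummer} with an irrational slope slightly larger than $s$. For $0<y<b$, row $y$ of $P$ is then $sy-d<x\leq sy+d$. Row $b$ consists of $d+1$ consecutive integers in the corresponding range.

Let $0\neq f\in V$ have degree $y$ in $Y$. By symmetry its $Y$-exponents lie in $[-y,y]$. Write $f=\sum_l(X-1)^l\phi_l(Y)$. As $\phi_l$ vanishes to order at least $2d-l$ at $Y=1$, it is zero when $2d-l>2y$. So the coefficient of $Y^y$ in $f$ has at least $2(d-y)_+$ zeros at $X=1$.

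If $\gamma=2$, we also specialize two of the $n$ points to $(X,Y)=(2,\infty)$ and $(3,\infty)$, where $Y^{-b}V$ is holomorphic. This forces $2(y-\rho)_+$ further zeros of that coefficient.

Using the torus action, degenerate the resulting space to the span of its leading monomials, ordered first by $y$ and then by $x$. In each row, the forced zeros exclude the same number of initial points. After translation by $(-d,0)$, the leading exponents therefore lie in a set $Q$ consisting of the origin, the lattice points with
\begin{equation}\label{rows}
sy-2\min\{y,\rho\}<x\leq sy
\end{equation}
and $0<y<b$, and $2\rho-d+1$ lattice points satisfying \eqref{rows} with $y=b$.

Let $T$ be the polygon with vertices $(0,0)$, $((s-2)\rho,\rho)$, $(sb-2\rho,b)$ and $(sb,b)$. Its area is $A=2\rho b-\rho^2$, and
\begin{equation}\label{count}
|Q|=A+2-(d-\rho),\qquad v+1=|Q|-n_1m(m+1)/2 .
\end{equation}
By \eqref{rows}, each column of $Q$ has at most $M$ points. Let $\lambda_j$ be the number of columns with more than $j$ points. Applying \eqref{vdm} in $Y$ and then in $X$ gives
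\[
h^0(\cl)\leq h(W(\lambda);m^{n_1}).
\]

\emph{Step 3: the sequence $\lambda$.} The length of the vertical chord of $T$ rises linearly to $M$, stays constant, and falls linearly to $0$; here we use $b\geq M$. For $0\leq t\leq M$, let $\Lambda(t)$ be the length of the interval over which the chord has length at least $t$. Then $\Lambda$ is affine, $\sum_j\Lambda(j+\frac12)=A$, and its slope is $-\sigma$, where
\[
\sigma=s+\tfrac12s|s-2|\leq\max\{2,s^2/2\}.
\]
We claim that
\begin{equation}\label{error}
|\lambda_j-\Lambda(j+\tfrac12)|\leq\delta_0,\qquad
\delta_0=\begin{cases}\sigma/2+1&\text{if }\gamma\geq6,\\ s+4&\text{if }\gamma=2.\end{cases}
\end{equation}

A column with more than $j$ points lies over the interval for $t=j$. Conversely, a column over the interior of the interval for $t=j+1$ has more than $j$ points. For $j=N$ this holds because \eqref{rows} includes the side $x=sy$. Thus $\Lambda(j+1)-1\leq\lambda_j\leq\Lambda(j)+1$, which proves the first case.

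Let $\gamma=2$, so that $s>2$ and $\Lambda(t)=sb-s^2t/2$. A column $x\geq1$ has more than $j$ points exactly when $(x,\lceil x/s\rceil+j)\in Q$. If row $b$ were full, these $x$ would be the integers in
\[
\bigcup_{y=1}^{b-j}\bigl(sy-\psi(y),\,sy\bigr],\qquad\psi(y)=\min\{s,(2y-(s-2)j)_+\}.
\]
This set is a union of at most $s/2+2$ disjoint intervals. By the midpoint rule, its length $\sum\psi(y)$ is within $\frac14$ of
\[
\int_{-\infty}^{b-j+1/2}\psi(y)\,dy=\Lambda(j+\tfrac12)+\frac s2 .
\]
The points missing from row $b$ remove at most $s+1$ of these integers, and the origin adds at most one. This proves \eqref{error}.

\emph{Step 4: conclusion.} Write $n_1=4\nu+4+n_0$ with $n_0\in\{0,2,3,5\}$. Take $r$ as in Lemma~\ref{fold}, and put
\[
R(j)=\Lambda(j+\tfrac12)-\mu^*(j)-j-1 .
\]
By \eqref{count}, $\sum r_j+m+1-2\nu m(m+1)=v+1$. So Lemmas~\ref{fold} and~\ref{absorb} prove the theorem, once the hypotheses of the latter are checked.

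By \eqref{mu}, \eqref{count} and \eqref{error} we may take $\delta=\delta_0+n_0/8$, and
\[
\varepsilon=\bigl|\tfrac52+\tfrac{n_0}{8}-(d-\rho)\bigr|\leq m\bigl(\tfrac54+\tfrac{n_0}{16}\bigr).
\]
Since $M\leq5m/2$, the inequality $M\delta+\varepsilon\leq\nu m$ holds if $\nu\geq\frac52\delta_0+\frac38n_0+\frac54$. The slope of $R$ lies in $[-\sigma-\frac74,0]$. So it suffices that
\begin{equation}\label{final}
n_1\geq10\delta_0+\tfrac{43}{2}\qquad\text{and}\qquad\nu\geq\sigma+\tfrac74 .
\end{equation}

If $\gamma\geq6$, then $\sigma\leq\max\{2,(n+1)/12\}$. The first inequality reads $n\geq5\sigma+\frac{63}{2}$, which holds for $n\geq55$. It gives $\nu\geq\frac52\delta_0$, and hence the second.

If $\gamma=2$, put $t=\sqrt{(n+1)/2}$, so that $t>8.39$. Then $s<t-\frac45$, $\sigma=s^2/2$, $n_1=2t^2-3$ and $\nu\geq t^2/2-3$. The two inequalities \eqref{final} follow from $2t^2-10t\geq56.5$ and $0.8\,t\geq5.07$ respectively, and both of these hold.
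\end{proof}

\end{document}
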